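# Local regions and canonical bases for representations of reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be any finite dimensional representation of a connected reductive complex group $G$. The roots of $G$ and the weights of $N$ cut the real Cartan subalgebra into regions, and each region determines a generalized Springer sheaf on $N$. We decompose all of these sheaves by a finite recursion whose only input is the hyperplane arrangement. The recursion computes (1) the characters of the irreducible modules of affine Hecke algebras and of the irreducible Gelfand–Tsetlin modules of every quantized Coulomb branch, (2) the intersection cohomology of the closure of every Hesselink stratum in every representation, and (3) all Hodge numbers of the zero locus of a general section of any globally generated, completely reducible homogeneous bundle on a flag variety.

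## 0. Introduction

Ram's theory of generalized standard Young tableaux [Ra] rests on three facts about the affine Hecke algebra $\tilde H$.

(a) A central character $t$ determines a hyperplane arrangement, whose regions are the *local regions* $(t,J)$.

(b) The weight multiplicities of a finite dimensional $\tilde H$-module are constant on local regions.

(c) The character of an irreducible calibrated module is the indicator function of one local region.

This leaves the question of which functions on local regions are the characters of the other irreducible modules. Their values are multiplicities of simple perverse sheaves in certain direct images on a representation of the centralizer of $t$.

We show that the arrangement determines these multiplicities, and that this is true for **every** representation $N$ of a connected reductive group $G$. After adjoining the scalars to $G$, each region $C$ of the arrangement of roots and weights gives a proper map $G\times_{B_C}N_C\to N$. Let $\mathcal L_C$ be the direct image of the constant sheaf.

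(A) The simple constituents of the $\mathcal L_C$ form a basis of the span of the regions, taken modulo the radical of the form
$$(C,D)=(1-v^2)^{-\operatorname{rank}G}\sum_{w\in W}v^{d(C,wD)}.$$
Here $d(C,D)$ is the number of weights minus the number of roots which separate $C$ from $D$.

(B) If $N\ne0$, each constituent has a Langlands datum for at least one of two opposite directions.

(C) The basis in (A), and so the decomposition of every $\mathcal L_C$, is computed by the recursion (1.9).

Section 1 gives the combinatorial definitions. Section 2 describes the morphisms between the $\mathcal L_C$, and Section 3 proves (A), (B) and (C). Sections 4, 5 and 6 contain the applications, and Section 7 works out an example.

The relation to earlier work is as follows.

*(1) Algorithms.* For quiver representations the constituents are Lusztig's canonical basis [Lu1], which can be computed inside the quantum group (see [Le]). For graded Lie algebras there are algorithms of Lusztig [Lu2] and Lusztig–Yun [LY], and these apply to Hecke algebras (see [Ci]). They use $\mathfrak{sl}_2$-triples and the finiteness of the set of nilpotent orbits. A general representation has none of this structure. Its convolution algebra was described by Sauter [Sa] and Webster [We1], and Webster [We2] reduced the character problem for Coulomb branches to the decomposition of the $\mathcal L_C$. I know of no earlier combinatorial determination of this decomposition for general $N$.

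*(2) Zero loci.* The Koszul complex and Bott's theorem give the Euler characteristics $\chi(Y,\Omega^p)$ of a zero locus $Y$. For a bundle which is not ample they often leave the individual Hodge numbers undetermined. For varieties of linear spaces on complete intersections, answers are known in low degrees [DM], for lines on cubics [GS], and for pencils of quadrics [CVX]. Theorem 6.2 covers all cases.

*(3) Method.* The form is a symmetrization of Varchenko's [Va]. Playing a Langlands classification against its opposite is an idea of Evens and Mirković [EM], and it also appears in [Lu2]. The convexity argument in Proposition 3.1 is modeled on Kempf's [Ke], and it takes the place of the theory of nilpotent orbits.

The recursion uses subtraction, so it is not a rule which counts tableaux. All coefficients have characteristic $0$.

## 1. Local regions

**(1.1) The data.** Let $G$ be a connected reductive complex group with maximal torus $T$ of dimension $n$, Weyl group $W$ and set of roots $R$. Fix a $W$-invariant inner product on $\mathfrak h_{\mathbb R}=X_*(T)\otimes\mathbb R$. Let $N$ be a finite dimensional representation of $G$, with multiset of weights $\Phi$. We assume that
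$$\text{there is a $W$-invariant } \zeta\in\mathfrak h_{\mathbb R} \text{ with } \beta(\zeta)>0 \text{ for all }\beta\in\Phi. \tag{1.2}$$
This loses nothing, since $G$ may be replaced by $G\times\mathbb C^*$ with $\mathbb C^*$ acting by scalars.

For $\nu\in\mathfrak h_{\mathbb R}$, the roots and weights which are $\ge0$ at $\nu$ define a parabolic subgroup $P_\nu\supseteq T$ and a $P_\nu$-stable subspace $N_\nu$. Those which vanish at $\nu$ define a Levi subgroup $G^\nu$ and a representation $N^\nu$ of it. The Weyl group $W^\nu$ of $G^\nu$ is the stabilizer of $\nu$. The pair $(G^\nu,N^\nu)$ again satisfies (1.2), and objects attached to it carry a superscript $\nu$.

**(1.3) Regions.** A *region* is a connected component of the complement of the hyperplanes $\ker\gamma$, $\gamma\in R\cup\Phi$. The *local regions* are those in the dominant Weyl chamber. They represent the $W$-orbits of regions. Put
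$$d(C,D)=\#\{\beta\in\Phi\mid\beta(C)\beta(D)<0\}-\#\{\alpha\in R\mid\alpha(C)\alpha(D)<0\},$$
and define $d(C,\nu)$ for a point $\nu$ in the same way. Let $V$ be the $\mathbb Q(v)$-span of the regions, modulo the radical of the symmetric bilinear form
$$(C,D)=(1-v^2)^{-n}\sum_{w\in W}v^{d(C,wD)}. \tag{1.4}$$
Then $wC=C$ in $V$. Rational functions are always expanded at $v=0$.

Each region $C$ lies in a unique region $C^\nu$ of $(G^\nu,N^\nu)$. The map $C\mapsto C^\nu$ becomes a bijection when restricted to the regions with $\nu\in\overline C$. Call its inverse $\operatorname{Ind}_\nu$.

**Lemma 1.5.** *For a region $C$ and a linear combination $y$ of regions of $(G^\nu,N^\nu)$,*
$$(C,\operatorname{Ind}_\nu y)=\sum_{w\in W^\nu\backslash W}v^{d(wC,\nu)}\,\big((wC)^\nu,y\big).$$
*In particular $\operatorname{Ind}_\nu$ defines a linear map $V^\nu\to V$.*

*Proof.* If $\nu\in\overline D$ and $u\in W^\nu$, then
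$$d(uwC,D)=d(wC,\nu)+d^\nu\big(u(wC)^\nu,D^\nu\big).$$
Sum over $u$ and $w$. ∎

**(1.6) Heights.** Suppose $N\ne0$. Let $\mathfrak h_0$ be the intersection of all the hyperplanes, and let $\theta_0$ be the projection of $\zeta$ to $\mathfrak h_0^\perp$. This vector is nonzero and $W$-invariant. Fix $\theta=\pm\theta_0$.

Let $\nu_C$ be the point of the cone $\overline C$ nearest to $\theta$, and call $\operatorname{ht}(C)=|\nu_C|$ the *height* of $C$. Then $\operatorname{ht}(wC)=\operatorname{ht}(C)$, and
$$\langle\theta,\nu_C\rangle=|\nu_C|^2,\qquad \langle\theta,\lambda\rangle\le\operatorname{ht}(C)\,|\lambda|\quad\text{for }\lambda\in\overline C. \tag{1.7}$$
Regions are open, so each has positive height for at least one choice of $\theta$.

Let $\Sigma_\theta$ be the finite set of nonzero points $\nu_C$, for $C$ a local region. Each $\nu\in\Sigma_\theta$ is orthogonal to $\mathfrak h_0$, so $(G^\nu,N^\nu)$ has fewer hyperplanes than $(G,N)$.

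**Lemma 1.8.** *Suppose $b_1,\dots,b_s\in V$ satisfy $(b_i,b_j)\in\delta_{ij}+v\mathbb Q[[v]]$. For each $y\in V$ there is a unique element*
$$y'=y-\sum_i m_ib_i,\qquad m_i\in\mathbb Q[v+v^{-1}],$$
*such that $(y',b_i)\in v\mathbb Q[[v]]$ for all $i$.*

*Proof.* Suppose the lowest power in the $(y,b_i)$ is $v^{-k}$ with $k\ge0$, and let $c_i$ be its coefficients. Subtracting $\sum c_i(v+v^{-1})^kb_i$ removes this power, and repeating the step gives $y'$.

For uniqueness, let $m_i\in\mathbb Q[v+v^{-1}]$ be not all zero. The lowest power in the $m_i$ has exponent $\le 0$, and it appears in some $(\sum m_ib_i,b_j)$. ∎

Call $y'$ the *reduction* of $y$ by $b_1,\dots,b_s$.

**(1.9) The recursion.** Define $\mathbf B\subset V$ by induction on the number of hyperplanes.

If $N=0$, put $\mathbf B=\{C/[W]\}$, where $[W]=\sum_w v^{2\ell(w)-\ell(w_0)}$. If $N\neq0$, proceed as follows.

1. For $\theta=\theta_0$, list the elements $\operatorname{Ind}_\nu x$, for $\nu\in\Sigma_\theta$ and $x\in\mathbf B^\nu$, so that $|\nu|$ is weakly decreasing.
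2. Append the corresponding list for $\theta=-\theta_0$.
3. Go through the combined list. Reduce each entry by the elements kept so far, and keep the result if it is nonzero.

Let $\mathbf B$ be the set of elements kept. The proof of Theorem 3.2 shows that the hypothesis of Lemma 1.8 holds at every step.

## 2. The sheaves $\mathcal L_C$

**(2.1) Constituents.** We work in the $G$-equivariant derived category of $N$ with coefficients in $\mathbb Q$ [BL]. For a region $C$ and $\lambda\in C$, put
$$B_C=P_\lambda,\qquad N_C=N_\lambda,\qquad \tilde N_C=G\times_{B_C}N_C.$$
The natural map $\pi_C\colon\tilde N_C\to N$ is proper. Define
$$\mathcal L_C=(\pi_C)_*\mathbb Q[\dim\tilde N_C].$$
A representative of $w\in W$ identifies $\tilde N_{wC}$ with $\tilde N_C$ over $N$, so $\mathcal L_{wC}=\mathcal L_C$.

The complex $\mathcal L_C$ is self dual. By the decomposition theorem [BBD], [BL], it is a sum of shifts of simple perverse sheaves, its *constituents*. Let $\mathcal B$ be the set of constituents of all the $\mathcal L_C$. Let $K$ be the $\mathbb Q(v)$-vector space with basis $\mathcal B$, in which $b[-k]$ has class $v^kb$. Give $K$ the bilinear form
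$$(b,b')=\sum_{k\ge0}\dim\operatorname{Hom}(b,b'[k])\,v^k.$$

**(2.2) Induction.** Pull back along $N_\nu\to N^\nu$, extend equivariantly to $G\times_{P_\nu}N_\nu$, and push forward to $N$. With a suitable shift, this is a functor $\operatorname{Ind}_\nu$ which commutes with Verdier duality.

If $\nu\in\overline C$, then $B_C$ and $N_C$ are the preimages of $B_{C^\nu}$ and $N_{C^\nu}$. Hence
$$\operatorname{Ind}_\nu\mathcal L_{C^\nu}=\mathcal L_C. \tag{2.3}$$

**(2.4) Intertwiners.** By the equivariant form of [CG, §8.6],
$$\operatorname{Hom}^\bullet(\mathcal L_D,\mathcal L_C)=H^{BM,G}_\bullet(\tilde N_C\times_N\tilde N_D),$$
and composition is convolution. This space is a module over $S=H_T^\bullet(\mathrm{pt})=H_G^\bullet(\tilde N_C)$.

Let $O(C,D)$ be the $G$-orbit of the base point of $G/B_C\times G/B_D$. The part of the fiber product which lies over it is
$$Z(C,D)=G\times_{B_C\cap B_D}(N_C\cap N_D).$$
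An *intertwiner* $\tau_{C,D}$ is a class which is supported over $\overline{O(C,D)}$ and restricts to the fundamental class of $Z(C,D)$. The class of $\overline{Z(C,D)}$ is an example.

A region $E$ is *between* $C$ and $D$ if every root or weight which has the same sign on $C$ and $D$ has that sign on $E$. The next proposition is essentially contained in [Sa] and [We1].

**Proposition 2.5.**

(a) *Any choice of intertwiners $\tau_{C,wD}$, $w\in W$, is an $S$-basis of $\operatorname{Hom}^\bullet(\mathcal L_D,\mathcal L_C)$. The degree of $\tau_{C,wD}$ is $d(C,wD)$.*

(b) *If $E$ is between $C$ and $D$, then $\tau_{C,E}\tau_{E,D}$ is an intertwiner for $(C,D)$.*

(c) *If $\nu\in\overline C\cap\overline D$, then $\operatorname{Ind}_\nu$ is $S$-linear and takes an intertwiner for $(C^\nu,D^\nu)$ to one for $(C,D)$.*

*Proof.* (a) The Bruhat decomposition stratifies the fiber product by the $Z(C,wD)$. The equivariant homology of each stratum is even and is free over $S$ on the fundamental class. So the long exact sequences of the stratification break into short exact ones, and this gives the basis. The degree is
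$$\dim\tilde N_C+\dim\tilde N_D-2\dim Z(C,wD)=d(C,wD).$$

(b) The lengths of the relative positions of $(B_C,B_E)$ and $(B_E,B_D)$ add. So the convolution is supported over $\overline{O(C,D)}$. Over $O(C,D)$ the middle flag is unique, and the convolution is computed there by the fiber product of $Z(C,E)$ and $Z(E,D)$ over $\tilde N_E$.

Since $E$ is between $C$ and $D$,
$$(N_C\cap N_E)+(N_E\cap N_D)=N_E,\qquad N_C\cap N_D\subseteq N_E,\qquad B_C\cap B_D\subseteq B_E.$$
The first relation and $G$-equivariance show that the fiber product is transverse. The other two show that it projects isomorphically onto $Z(C,D)$.

(c) On Borel–Moore homology, $\operatorname{Ind}_\nu$ is smooth pullback to the fiber product of $\tilde N_C$ and $\tilde N_D$ over $G\times_{P_\nu}N_\nu$, followed by pushforward along its closed embedding in $\tilde N_C\times_N\tilde N_D$. Both maps are $S$-linear. For $u\in W^\nu$, the preimage of $Z(C^\nu,uD^\nu)$ is $Z(C,uD)$. ∎

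## 3. Classification of the constituents

**Proposition 3.1.** *Let $\nu\in\Sigma_\theta$, and let $x\in\mathcal B^\nu$ be self dual with $\operatorname{End}(x)=\mathbb Q$. Then*
$$\operatorname{Ind}_\nu x=b(\nu,x)\oplus\mathcal F,$$
*where $\mathcal F$ collects the shifts of constituents of the $\mathcal L_E$ with $\operatorname{ht}(E)>|\nu|$, and $b(\nu,x)$ is either zero or a self dual element of $\mathcal B$ with endomorphism ring $\mathbb Q$.*

*Proof.* Choose $C$ with $\nu\in\overline C$ such that a shift of $x$ is a summand of $\mathcal L_{C^\nu}$. Let $I$ be the graded ideal spanned by the morphisms which factor through a shift of some $\mathcal L_E$ with $\operatorname{ht}(E)>|\nu|$. We claim that
$$\operatorname{End}^\bullet(\mathcal L_C)=\operatorname{Ind}_\nu\big(\operatorname{End}^\bullet(\mathcal L_{C^\nu})\big)+I.$$
By Proposition 2.5(a), it is enough to find an intertwiner $\tau_{C,wC}$ in the right side for each $w\in W$. If $w\nu=\nu$, this is Proposition 2.5(c).

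Suppose $w\nu\ne\nu$. Since $\theta$ is $W$-invariant, (1.7) and the strict triangle inequality give
$$\langle\theta,\nu+w\nu\rangle=2|\nu|^2>|\nu|\,|\nu+w\nu|.$$
Choose $\lambda\in C$ near $\nu$ and $\lambda'\in wC$ near $w\nu$, so that $\lambda+\lambda'$ lies in a region $E$ and
$$\langle\theta,\lambda+\lambda'\rangle>|\nu|\,|\lambda+\lambda'|.$$
Then $E$ is between $C$ and $wC$, and $\operatorname{ht}(E)>|\nu|$ by (1.7). By Proposition 2.5(b), $\tau_{C,E}\tau_{E,wC}$ is an intertwiner which lies in $I$. This proves the claim.

Multiply the claimed equality on both sides by the idempotent of $\operatorname{Ind}_\nu x$, and take degree $0$. It follows that $\operatorname{End}(\operatorname{Ind}_\nu x)/I$ is a quotient of $\operatorname{End}(x)=\mathbb Q$.

By the Krull–Schmidt theorem, the identity of an indecomposable summand of $b(\nu,x)$ is not in $I$. Hence there is at most one such summand. It is a shift of a simple perverse sheaf, so its endomorphism ring is a division algebra, and this algebra embeds in $\mathbb Q$.

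Finally, $\operatorname{Ind}_\nu x$ and all the $\mathcal L_E$ are self dual. So $b(\nu,x)$ is self dual, and the shift is zero. ∎

**Theorem 3.2.** *The map $C\mapsto[\mathcal L_C]$ is an isometry $V\to K$ which carries $\mathbf B$ onto $\mathcal B$. Thus, if*
$$C=\sum_{b\in\mathbf B}m_{C,b}(v)\,b\qquad\text{in }V,$$
*then the coefficient of $v^k$ in $m_{C,b}$ is the multiplicity of $b[-k]$ in $\mathcal L_C$. Every $b\in\mathcal B$ is self dual and has endomorphism ring $\mathbb Q$.*

*Proof.* If $N=0$, then $\mathcal L_C$ is $[W]$ times the constant sheaf, and its norm is given by Proposition 2.5(a). Now let $N\ne0$, and assume the theorem for pairs with fewer hyperplanes. The entries of the combined list in (1.9) then correspond to complexes $\operatorname{Ind}_\nu x$.

Let $E$ be a local region of positive height for $\theta$. By (2.3), each constituent of $\mathcal L_E$ is a constituent of an entry $\operatorname{Ind}_{\nu_E}x$. Using Proposition 3.1, we obtain two facts.

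(i) Every element of $\mathcal B$ occurs in some entry, because every region has positive height for $\theta_0$ or for $-\theta_0$.

(ii) Each entry is the sum of $b(\nu,x)$ and of shifts of constituents of earlier entries.

So every $b\in\mathcal B$ has the form $b(\nu,x)$, and the last assertion follows. Induction along the list shows that the entries span $K$. By the inductive hypothesis and (2.3), the class of each entry is a combination of the $[\mathcal L_C]$. Hence the $[\mathcal L_C]$ span $K$.

Since the elements of $\mathcal B$ are self dual, their multiplicities in $\mathcal L_C$ and in $\operatorname{Ind}_\nu x$ lie in $\mathbb Q[v+v^{-1}]$. Therefore $([\mathcal L_D],[\mathcal L_C])$ is the graded dimension of $\operatorname{Hom}^\bullet(\mathcal L_D,\mathcal L_C)$. By Proposition 2.5(a), this is (1.4).

We also have
$$(b,b')\in\delta_{bb'}+v\mathbb Z[[v]],$$
so the form on $K$ is nondegenerate. The kernel of $C\mapsto[\mathcal L_C]$ is therefore the radical of (1.4), and $V\cong K$.

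Suppose that, when an entry is reached, the elements kept are exactly the constituents of the earlier entries. By uniqueness in Lemma 1.8, reduction deletes exactly these constituents from the entry. By (ii), what remains is zero or one new element of $\mathcal B$. By induction and (i), $\mathbf B=\mathcal B$. ∎

In particular, $|\mathcal B|$ is the rank of the matrix (1.4). We next determine which entries of each list contribute. For $\nu\in\Sigma_\theta$, call $x\in\mathbf B^\nu$ *tempered* if the function $\langle\theta-\nu,\cdot\rangle$ is $\le0$ on every region of $(G^\nu,N^\nu)$ in which $x$ occurs.

**Theorem 3.3.** *Suppose $N\ne0$. The map $(\nu,x)\mapsto b(\nu,x)$ is a bijection from the pairs with $\nu\in\Sigma_\theta$ and $x$ tempered onto the set $\mathcal B_\theta$ of constituents of regions of positive height. Moreover $\mathcal B=\mathcal B_\theta\cup\mathcal B_{-\theta}$.*

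*Proof.* Let $V_>$ be the span of the regions of height $>|\nu|$. An entry $\operatorname{Ind}_{\nu'}x'$ with $|\nu'|>|\nu|$ is a combination of regions whose closures contain $\nu'$, so it lies in $V_>$ by (1.7). By (ii), $V_>$ is therefore also the span of the constituents of the regions of height $>|\nu|$.

Suppose $x$ is not tempered. Then it occurs in a region $C^\nu$, with $\nu\in\overline C$, which contains a point $\lambda$ with $\langle\theta-\nu,\lambda\rangle>0$. For small $\epsilon>0$, the point $\mu=\nu+\epsilon\lambda$ lies in $C$ and satisfies $\langle\theta,\mu\rangle>|\nu||\mu|$. So $\operatorname{ht}(C)>|\nu|$ and $b(\nu,x)=0$. Thus every element of $\mathcal B_\theta$ comes from a tempered pair.

Now let $x$ be tempered. Let $x^*\in V^\nu$ be its dual basis vector, and put $f=(\,\cdot\,,\operatorname{Ind}_\nu x^*)$. Expand $f(C)$ by Lemma 1.5. If the term indexed by $w$ is nonzero, then $x$ occurs in $(wC)^\nu$, and so
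$$\langle\theta,\lambda\rangle=\langle\theta,w\lambda\rangle\le\langle\nu,w\lambda\rangle\le|\nu||\lambda|\qquad\text{for all }\lambda\in\overline C.$$
Taking $\lambda=\nu_C$ shows that $f(V_>)=0$.

Suppose $\overline C$ contains $\nu'\in\Sigma_\theta$ with $|\nu'|=|\nu|$. Taking $\lambda=\nu'$ forces $w\nu'=\nu$. Both points are dominant, so $\nu'=\nu$ and $w\in W^\nu$. Hence
$$f\big(b(\nu',x')\big)=f(\operatorname{Ind}_{\nu'}x')=\delta_{\nu\nu'}\delta_{xx'}.$$
So $b(\nu,x)$ is nonzero and differs from the other $b(\nu',x')$ with $|\nu'|=|\nu|$. It also determines $|\nu|$, as the greatest height of a region in which it occurs. The last assertion was noted in (1.6). ∎

**(3.4) Points on hyperplanes.** For any $\lambda\in\mathfrak h_{\mathbb R}$, define $\mathcal L_\lambda$ from $G\times_{P_\lambda}N_\lambda\to N$ as in (2.1). Let $C$ be a region whose closure contains $\lambda+\epsilon\zeta$ for small $\epsilon>0$. Then $N_C=N_\lambda$ and $B_C\subseteq P_\lambda$, so $\tilde N_C$ is a flag bundle over $G\times_{P_\lambda}N_\lambda$. The multiplicity of $b$ in $\mathcal L_\lambda$ is therefore
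$$m_{\lambda,b}=m_{C,b}/[W^\lambda].$$

## 4. The connection to affine Hecke algebras

**(4.1) The arrangement of a central character.** Let $\tilde H$ be the affine Hecke algebra of [Ra, §2], defined with the weight lattice, and suppose $q^2\ne1$. Regard a central character $t$ as an element of a maximal torus of the corresponding simply connected group. Its centralizer $G_t$ is connected and has roots $\pm Z(t)$. Take
$$G=G_t\times\mathbb C^*,\qquad N=\{x\in\mathfrak g\mid\operatorname{Ad}(t)x=q^2x\}.$$

Where the last coordinate is $0$, our arrangement consists of the $H_\alpha$ with $\alpha\in Z(t)\cup P(t)$. So each of Ram's local regions $(t,J)$ lies in one of ours, which we call $C_J$. Where the last coordinate is $\pm1$, the hyperplanes from $P(t)$ are translated, as in the Shi arrangement.

**Theorem 4.2.** *The irreducible $\tilde H$-modules $M_b$ with central character $t$ are indexed by the $b\in\mathbf B$ which occur in some $C_J$, and*
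$$\dim(M_b)^{\rm gen}_{wt}=m_{C_J,b}(1)\qquad\text{for }w\in\mathcal F^{(t,J)}.$$
*In particular $\dim M_b=\sum_J m_{C_J,b}(1)\,|\mathcal F^{(t,J)}|$.*

*Proof.* By [CG, 8.1.5, 8.6.7, 8.6.12], the irreducible modules are the multiplicity spaces of the constituents of the direct image from the $(t,q^2)$-fixed locus of the Springer resolution. This locus has one component for each $w\in\bigsqcup_J\mathcal F^{(t,J)}$, and the component for $w\in\mathcal F^{(t,J)}$ is $\tilde N_{C_J}$. On it, $X^\lambda$ acts by $(wt)(X^\lambda)$ times a unipotent operator. Now apply Theorem 3.2.

Other sign conventions replace $N$ by $N^*$ or $C$ by $-C$. These changes preserve (1.4) and interchange the two lists in (1.9), so they give the same set of characters. ∎

**(4.3) Coulomb branches.** Let $U$ be the quantized Coulomb branch algebra [BFN] of a connected reductive group and an arbitrary representation, with specialized flavor parameters. Webster [We2, §4] proves the following.

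The Gelfand–Tsetlin modules of $U$ split according to the orbits of the extended affine Weyl group on weights. For a given orbit, let $(G,N)$ be the pair defined by the integral roots and weights, with the flavor torus included in $G$. To each weight $\mu$ he attaches a direct image sheaf, which is one of the sheaves $\mathcal L_{\lambda(\mu)}$ of (3.4). The irreducible modules correspond to the constituents $b$ of these sheaves. The generalized $\mu$-weight space has dimension equal to the total multiplicity of $b$ in $\mathcal L_{\lambda(\mu)}$.

Combining this with Theorem 3.2 gives the following.

**Corollary 4.4.** *The weight multiplicities of every irreducible Gelfand–Tsetlin module of $U$ are the numbers $m_{\lambda(\mu),b}(1)$ computed by (1.9).*

## 5. Intersection cohomology

**(5.1) The varieties.** For $\lambda\in\mathfrak h_{\mathbb R}$, put $X_\lambda=G\cdot N_\lambda$. This is a closed irreducible cone. When $G$ contains the scalars, $N_\lambda$ can be the span of the weight spaces in any affine half space. The $X_\lambda$ then include:

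- the closures of all Hesselink strata, and so all irreducible components of the nullcone [He];
- the discriminant of forms of degree $d$, obtained from the monomials of degree $\le d-2$ in the first variable;
- the dual varieties of Segre varieties, obtained from the basis tensors which differ from $e_1\otimes\cdots\otimes e_1$ in at least two places.

Let $\mathbf 1\in\mathbf B$ be the class of $\mathcal L_\zeta=\mathbb Q_N[\dim N]$, and put
$$h_b=v^{-\dim N}\,(\mathbf 1,b)/(\mathbf 1,\mathbf 1).$$

**Theorem 5.2.** *Exactly one $b\in\mathbf B$ contributes to the lowest term of $\sum_b m_{\lambda,b}h_b$. This $b$ is the intersection complex of $X_\lambda$, and*
$$h_b=v^{-\dim X_\lambda}\sum_k\dim IH^k(X_\lambda)\,v^k.$$

*Proof.* The module $H_G^\bullet(\tilde N_C)=S$ is free over $H_G^\bullet(\mathrm{pt})$, and its quotient by the augmentation ideal is $H^\bullet(\tilde N_C)$. Both properties pass to summands of $\mathcal L_C$. Since $(\mathbf 1,\mathbf 1)$ is the graded dimension of $H^\bullet_G(\mathrm{pt})$, it follows that $h_b$ is the graded dimension of $H^\bullet(N,b)$.

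So $\sum m_{\lambda,b}h_b$ is a shift of the Poincaré polynomial of $G\times_{P_\lambda}N_\lambda$. Its lowest term comes from the one dimensional space $H^0$.

Let $\pi\colon G\times_{P_\lambda}N_\lambda\to N$ be the projection. The unit $\mathbb Q_N\to\pi_*\mathbb Q$ spans $H^0$, so it factors through a single summand $b[k]$. The unit is nonzero at every point of $X_\lambda$. Hence $b$ has support $X_\lambda$, and its irreducible local system has a nonzero section. That local system is therefore trivial. ∎

Since $X_\lambda$ is a cone, $IH^\bullet(X_\lambda)$ is also the local intersection cohomology at the vertex. The theorem does not give the stalks at other points.

## 6. Hodge numbers of zero loci

**(6.1) General fibers.** For general $x\in N$, let
$$Y_\lambda=\{gP_\lambda\mid g^{-1}x\in N_\lambda\}.$$
This is the zero locus of a general section of the bundle with fiber $N/N_\lambda$. It is either empty or smooth and projective of dimension
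$$e_\lambda=\dim G/P_\lambda-\dim N/N_\lambda.$$
For $\lambda$ in a region $C$, write $Y_C$ and $e_C$.

Define $\chi(C)$ to be the value at $1\in T$ of
$$\sum_{w\in W}w\Bigg(\prod_{\substack{\alpha\in R\\ \alpha(C)<0}}\frac{v^{-1}-ve^{-\alpha}}{1-e^{-\alpha}}\ \prod_{\substack{\beta\in\Phi\\ \beta(C)<0}}\frac{1-e^{-\beta}}{v^{-1}-ve^{-\beta}}\Bigg).$$

**Theorem 6.2.** *The function $\chi$ extends to a $\mathbb Q(v)$-linear form on $V$, and*
$$\sum_{p,q}h^{p,q}(Y_\lambda)\,v^{p+q-e_\lambda}u^{p-q}=\sum_{b\in\mathbf B}m_{\lambda,b}(v)\cdot\big(\chi(b)\big|_{v=-u}\big).$$

*Proof.* By (3.4) and the flag bundle formula, it is enough to treat a region $C$. Take $x$ in a dense open set over which every $\pi_C$ is smooth and every $b[-\dim N]$ is a local system, possibly zero.

By Proposition 2.5(a), $\operatorname{Hom}^\bullet(\mathcal L_D,\mathcal L_C)$ is spanned by products of Chern classes with classes of subvarieties. On stalks at $x$, its elements therefore act by algebraic correspondences $H^\bullet(Y_D)\to H^\bullet(Y_C)$. These preserve the grading of complex cohomology by $p-q$.

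Applying this to an idempotent grades each stalk $b_x\otimes\mathbb C$ by $p-q$. Applying it to an isomorphism between two occurrences of $b$ shows that the grading does not depend on the occurrence. Let $\rho_b(u)$ be the graded dimension. Since $b_x$ lies in the single cohomological degree $-\dim N$, Theorem 3.2 gives
$$\sum_{p,q}h^{p,q}(Y_C)\,v^{p+q-e_C}u^{p-q}=\sum_b m_{C,b}(v)\,\rho_b(u). \tag{6.3}$$

Put $u=-v$ and $y=-v^2$. The left side of (6.3) becomes $v^{-e_C}\sum_p y^p\chi(Y_C,\Omega^p)$. Let $E$ be the bundle on $G/B_C$ with fiber $N/N_C$, and write $\Lambda_y=\sum_p y^p\Lambda^p$. The conormal sequence and the Koszul resolution give
$$\sum_p y^p\chi(Y_C,\Omega^p)=\chi\big(G/B_C,\ \Lambda_y(\Omega^1)\,\Lambda_{-1}(E^*)\,\Lambda_y(E^*)^{-1}\big),$$
as power series in $y$. By localization at the $T$-fixed points, $v^{-e_C}$ times the right side is $\chi(C)$.

So the linear form $b\mapsto\rho_b(-v)$ takes the value $\chi(C)$ on each region $C$. The regions span $V$, and hence $\rho_b(-v)=\chi(b)$. Substitute this in (6.3). ∎

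The proof also gives the monodromy decomposition. The irreducible summands of $H^\bullet(Y_\lambda)$ are indexed by the $b$ with $\chi(b)\ne0$, and they occur with graded multiplicities $m_{\lambda,b}$.

**Corollary 6.4.** *Let $E$ be a direct sum of irreducible globally generated homogeneous bundles on a flag variety $G'/P$. Then (1.9) and Theorem 6.2 compute all Hodge numbers of the zero locus of a general section of $E$. This applies in particular to the variety of $k$-planes on a general complete intersection in projective space.*

*Proof.* Write $E=E_1\oplus\cdots\oplus E_s$. Put $N_j=H^0(E_j)$, $N=\bigoplus N_j$ and $G=G'\times(\mathbb C^*)^s$, where the $j$th factor $\mathbb C^*$ scales $N_j$.

Choose $\lambda'$ with $P=P_{\lambda'}$. By the Borel–Weil theorem, the kernel of evaluation of $N_j$ at the base point is the sum of all the $\lambda'$-eigenspaces except the lowest. Choose $\lambda=(\lambda',c_1,\dots,c_s)$ to be negative on these lowest eigenspaces and positive on the others. Then $N_\lambda$ is the kernel of evaluation, and $Y_\lambda$ is the zero locus.

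For the last assertion take $E=\bigoplus_j\operatorname{Sym}^{d_j}\mathcal U^*$, where $\mathcal U$ is the tautological bundle on a Grassmannian. ∎

## 7. Binary cubics and type $G_2$

Let $G=GL_2$ and $N=\operatorname{Sym}^3\mathbb C^2$. There are five local regions $C_0,\dots,C_4$, with $\dim N_{C_j}=j$, and
$$(C_i,C_j)=\frac{v^{|i-j|}+v^{2-|4-i-j|}}{(1-v^2)^2}.$$

Put $[2]=v+v^{-1}$. The list for $\theta_0$ gives
$$b_4=C_4/[2],\qquad b_3=C_3-b_4,\qquad b_2=C_2.$$
The subtraction occurs because $(C_3,b_4)=(1-v^2)^{-2}$ has constant term $1$. The list for $-\theta_0$ adds
$$b_0=C_0/[2],\qquad b_1=C_1-b_0.$$
The multiplicities $m_{C_j,b}$ and the invariants of Sections 5 and 6 are as follows.

| | $C_0$ | $C_1$ | $C_2$ | $C_3$ | $C_4$ | $h_b$ | $\chi(b)$ |
|---|---|---|---|---|---|---|---|
| $b_0$ | $[2]$ | $1$ | | | | $1$ | $0$ |
| $b_1$ | | $1$ | | | | $v^{-2}$ | $0$ |
| $b_2$ | | | $1$ | | | $v^{-3}+v^{-1}$ | $0$ |
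| $b_3$ | | | | $1$ | | $v^{-2}$ | $2$ |
| $b_4$ | | | | $1$ | $[2]$ | $v^{-4}$ | $1$ |

The row $b_2$ says that the discriminant hypersurface has $IH^0=IH^2=\mathbb Q$. The row $b_3$ is the rank two local system formed from the three roots of a cubic.

This arrangement is also that of the central character $t_e$ of type $G_2$ in [Ra, §3]. Its local regions contain $1,1,2,1,1$ chambers, so the five irreducible modules have dimensions $3,1,2,1,3$. The middle three are Ram's calibrated modules, and the outer two are not calibrated.
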